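\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
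\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{\bf Optimal rates and Edgeworth expansions for the\\ edge statistics of Dyson Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract:} We study Dyson Brownian motion for any $\beta>0$ and any deterministic initial data, at any time and any spectral edge. We bound the total variation distance between the first $k$ particles at the edge and the Airy$_\beta$ process by explicit Lyapunov ratios of the initial data, with a constant depending only on $\beta$ and $k$. At an extremal edge the bound is sharp whenever it is small. It is the first case of an Edgeworth expansion to all orders, whose terms are universal differential operators applied to the Airy$_\beta$ law. For the square root initial data of Landon and Yau, the error $N^{-c}$ is replaced by its exact order $(N^{1/3}t)^{-2}$. The proof is based on an exact formula, in terms of a renormalized Dunkl operator, for the derivative of the edge statistics in the initial data.}

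\section{Introduction}

The extreme eigenvalues of a large random matrix are expected to forget almost everything about the model. After centering and scaling they should be described by the laws of Tracy and Widom \cite{TW}, or more generally by the Airy$_\beta$ point process \cite{RRV}. These laws play the role that the Gaussian plays for sums of independent variables. For such sums much more than convergence is known. The Berry--Esseen theorem bounds the error by a Lyapunov ratio, with a universal constant, and the Edgeworth expansion describes the error to all orders. This paper proves statements of the same form for Dyson Brownian motion (DBM) \cite{Dy}.

For $\beta=1$, DBM at time $t$ is the spectrum of $V+\sqrt t\,G$, where $V$ is deterministic and $G$ is a GOE matrix. Its relaxation is a main step in many proofs of universality. Landon and Yau \cite{LY} considered $V$ having a square root edge down to a scale $\eta_*\ge N^{-2/3}$. They showed that for $N^{\eps}\sqrt{\eta_*}\le t\le N^{-\eps}$, smooth statistics of the first few particles agree with those of the GOE up to an error $N^{-c}$, for some small $c>0$. Deformed ensembles with $t$ of order one had been treated earlier, see \cite{LS,CP}.

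This theorem has since been extended in several ways. Adhikari and Huang \cite{AH} allowed $\beta\ge1$ and a potential. Aggarwal and Huang \cite{AgH} proved edge rigidity assuming only a square root lower bound on the initial mass. They deduced universality, again with an unspecified polynomial rate, when the evolved density is regular. Huang, Xu and Xu \cite{HXX} recently obtained convergence to the Airy$_\beta$ line ensemble for all $\beta>0$, at a regular edge and a macroscopic time.

Explicit rates are known for more special models. Johnstone and Ma \cite{JM} proved the rate $N^{-2/3}$ for the GUE and, after a shift of the centering, for the GOE. Bornemann \cite{Bor} gave asymptotic expansions for the classical ensembles, and found that the terms he computed are combinations of derivatives of the limit law with polynomial coefficients. The optimal centering and the expansion of the density of the Gaussian $\beta$-ensemble are studied in \cite{FT,FRS}. Bourgade \cite{Bou} quantified the relaxation of DBM started from a Wigner matrix, and Landon and Xian \cite{LX} proved homogenization at the edge. Schnelli and Xu \cite{SX} obtained the rate $N^{-1/3+\eps}$ for Wigner matrices.

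We make no assumption on the initial data, the time, or $\beta>0$. To each edge of the free convolution we attach numbers $a_1,\dots,a_N$ with $\sum_i a_i^3=1$. We show that, after an explicit shift, the first $k$ particles at that edge are within
\[
C\Big[\Big(\sum_i a_i^4\Big)^2+\sum_i|a_i|^5\Big]
\]
of the Airy$_\beta$ law in total variation. We also give the complete expansion of the error and a matching lower bound. In the setting of \cite{LY} the error is of exact order $(N^{1/3}t)^{-2}$, for all $C\sqrt{\eta_*}\le t\le 1/C$.

The proof does not use coupling. We send the given initial particles to infinity while bringing in a large group of new particles that start from one point. This joins the model to a Gaussian $\beta$-ensemble. Continuous comparison with the position and scale of the edge held fixed is an idea of Lee and Schnelli \cite{LS}. Here the derivative along the path is computed exactly, in terms of a Dunkl operator \cite{Du} from which the mean field of the distant particles has been subtracted. This operator obeys bounds that do not depend on $N$, and the derivative expands in the power sums of the $a_i$. The same formula transfers the a priori estimates that we need from the Gaussian ensemble, where they are due to Bourgade, Mody and Pain \cite{BMP}.

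Dunkl operators were applied to edge limits by Gorin, Xu and Zhang \cite{GXZ}. Our calculus is an analytic variant of the Dunkl and Lax operators in infinitely many variables of \cite{SV,NS}. We identify the coefficients of the expansion from the loop equations and their classical Virasoro structure; see \cite{BH} for the loop equations of the Airy$_\beta$ process. To reach total variation we condition on all but a cluster of particles, in the spirit of the local measures of \cite{BEY}.

Section \ref{sec:main} states the results. Section \ref{sec:dbm} contains the main argument. It relies on a local law, a smoothing estimate and a computation of the coefficients, which are proved in Sections \ref{sec:ll}, \ref{sec:smooth} and \ref{sec:coef}. Section \ref{sec:lower} proves the lower bound and treats regular initial data. Appendix \ref{a:density} recalls the transition density.

\subsection{Asymptotic notation}
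Constants, including those implicit in $O(\cdot)$ and $\asymp$, may depend on $\beta$, $k$ and other parameters declared to be fixed. They never depend on $N$, $V$ or $t$. The large parameter in the proofs is an auxiliary power of two, denoted by $L$. A quantity is \emph{negligible} if it is $O(L^{-D})$ for every fixed $D$. An event holds with \emph{overwhelming probability} if its complement has negligible probability. For a signed measure we write $\|\mu\|=\sup_{|F|\le1}|\mu(F)|$. We set
\[
\theta=\frac\beta2,\qquad \fc=\frac2\beta-1,\qquad \Delta(x)=\prod_{j<l}(x_j-x_l).
\]

\section{Definition of model and main results}\label{sec:main}

Let $\beta>0$ and let $V_1\ge\dots\ge V_N$ be real numbers. We consider the ordered solution $\lambda_1\ge\dots\ge\lambda_N$ of
\begin{equation}\label{e:dbm}
\dd\lambda_i=\sqrt{\frac{2}{\beta N}}\,\dd B_i+\frac1N\sum_{j\ne i}\frac{\dd t}{\lambda_i-\lambda_j},\qquad \lambda_i(0)=V_i,
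\end{equation}
which exists for every $\beta>0$ \cite{CL}. We work with right edges. Left edges are obtained by reflection.

\begin{defn}\label{d:edge}
Let $t>0$. A number $\xi\in\rr\setminus\{V_1,\dots,V_N\}$ is an edge point if
\[
\frac tN\sum_i\frac1{(\xi-V_i)^2}=1,\qquad \sum_i\frac1{(\xi-V_i)^3}>0 .
\]
For an edge point we set $i_0=\#\{i:V_i>\xi\}$ and
\[
E=\xi+\frac tN\sum_i\frac1{\xi-V_i},\quad
\sigma=\frac tN\Big(\sum_i\frac1{(\xi-V_i)^3}\Big)^{1/3},\quad
a_i=\frac{t}{N\sigma(\xi-V_i)},\quad p_m=\sum_ia_i^m .
\]
\end{defn}

Thus $p_3=1$. By \cite{Bi}, the numbers $E$ are the right endpoints of the components of the support of the free convolution of $N^{-1}\sum_i\delta_{V_i}$ with the semicircle law of variance $t$. There is exactly one edge point with $\xi>V_1$, which we call \emph{extremal}.

Fix $k\ge1$, and assume that $i_0+k\le N$. For $\kappa\in\rr$ let
\[
Y^\kappa=\Big(\frac{\lambda_{i_0+j}(t)-E}{\sigma}+\kappa p_4\Big)_{1\le j\le k},\qquad\text{and put}\quad \kappa_\beta=\frac1\beta-\frac12 .
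\]
Let $\sA$ be the law of the $k$ largest points of the Airy$_\beta$ process. By \cite[Theorem 1.1]{RRV} it is the weak limit of the law of $(N^{2/3}(\lambda_j(1)-2))_{j\le k}$ when $V=0$. Let $F_\beta$ be the distribution function of the largest point. Our first result is the following.

\begin{thm}\label{t:be}
There is a constant $C=C(\beta,k)$ such that for all $N$, $V$, $t$ and every edge point,
\[
\|\Law(Y^{\kappa_\beta})-\sA\|\le C\Big(p_4^2+\sum_i|a_i|^5\Big).
\]
\end{thm}

To state the full expansion, let $\fL$ be the real unital algebra generated by the vector fields
\[
\cL_j=\sum_l x_l^j\,\del_{x_l},\qquad j\ge0 .
\]
The letter $\pi$ always denotes a partition, possibly empty, all of whose parts are at least $4$. We write $p_\pi=\prod_jp_{\pi_j}$, $|\pi|=\sum_j\pi_j$ and $\wt\pi=\sum_j(\pi_j-3)$.

\begin{thm}\label{t:exp}
Fix $\beta>0$ and $\kappa\in\rr$. There are operators $\cP_\pi\in\fL$, depending only on $\pi,\beta,\kappa$, with the following properties. For every $k$, the functional $F\mapsto\sA(\cP_\pi F)$ on $C_c^\infty(\rr^k)$ is given by an absolutely continuous finite signed measure $\sA_\pi$. For every integer $K\ge1$ there is $C=C(\beta,\kappa,k,K)$ such that, at every edge point with $p_4\le1$,
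\begin{equation}\label{e:exp}
\Big\|\Law(Y^\kappa)-\sum_{\wt\pi<K}p_\pi\sA_\pi\Big\|\le C\Big(p_4^K+\sum_i|a_i|^{K+3}\Big).
\end{equation}
The first operators are $\cP_\emptyset=1$, $\cP_{(4)}=(\kappa-\kappa_\beta)\cL_0$, and
\[
\cP_{(5)}=\frac15\cL_2-\frac{2}{5\beta}\cL_0^2,\qquad
\cP_{(4,4)}=-\frac14\cL_2+\Big(\frac1{4\beta}+\frac{(\kappa-\kappa_\beta)^2}{2}\Big)\cL_0^2 .
\]
\end{thm}

The next result shows that no other centering and scaling improves Theorem \ref{t:be}.

\begin{thm}\label{t:lower}
For every $M\ge1$ there is $c=c(\beta,M)>0$ such that the following holds. If $p_4\le c$ and $\sum_i|a_i|^5\le M(p_4^2+|p_5|)$, then
\[
\inf_{u>0,\,v\in\rr}\ \sup_{s\in\rr}\big|\pp[\lambda_{i_0+1}(t)\le s]-F_\beta(us+v)\big|\ge c\Big(p_4^2+\sum_i|a_i|^5\Big).
\]
At the extremal edge the second hypothesis always holds with $M=1$.
\end{thm}

Now suppose that $-V$ is $\eta_*$-regular in the sense of \cite[Definition 2.1]{LY}. We use only the following consequences, see \cite[Lemma C.1]{LY}: $\eta_*\ge N^{-2/3}$, no $V_i$ lies in $[\eta_*,1]$, and
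\begin{equation}\label{e:reg}
\frac1N\sum_i|u-V_i|^{-m}\asymp u^{3/2-m},\qquad 2\eta_*\le u\le\tfrac12,\quad 2\le m\le5 .
\end{equation}

\begin{cor}\label{c:reg}
For such $V$ and $C\sqrt{\eta_*}\le t\le1/C$ there is an edge point $\xi\asymp t^2$, with $\sigma\asymp N^{-2/3}$ and $p_4\asymp(N^{1/3}t)^{-1}$, at which
\[
\|\Law(Y^{\kappa_\beta})-\sA\|\asymp(N^{1/3}t)^{-2}.
\]
If $\beta\ne2$, then $\|\Law(Y^0)-\sA\|\asymp(N^{1/3}t)^{-1}$. The constants depend only on $\beta$, $k$ and those in \eqref{e:reg}.
\end{cor}

\noindent{\bf Remark.}
\begin{enumerate}
\item We have $\sum_i|a_i|^5\le p_4^{5/4}$. Hence $p_4\to0$ alone implies convergence in total variation at any edge. No bound on $\|V\|$ or on the length of the adjacent gap is assumed. At the extremal edge all $a_i$ are positive and $p_4^2\le p_5\le a_1^2$, so the error is of exact order $p_5$ when $p_5$ is small.
\item At the extremal edge, suppose that $V_1-V_M\le\frac12(Mt/N)^{1/2}$ for some $M$. Since $\xi-V_M\ge(Mt/N)^{1/2}$, we get $a_M\ge a_1/2$ and so $a_1^3\le8/M$. The error is then $O(M^{-2/3})$. Under the lower mass bound of \cite{AgH}, namely $V_1\le0$ and $\#\{i:V_i\ge-u\}\ge cNu^{3/2}$ for $\eta_*\le u\le1$, this gives $O((N^{1/3}t)^{-2})$ for $C\sqrt{\eta_*}\le t\le1$.
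\item For $k=1$ and $K=3$ the expansion reads, uniformly in $s$,
\begin{equation}\label{e:cdf}
\pp[Y^{\kappa_\beta}\le s]=F_\beta(s)+\Big(\frac{p_4^2}4-\frac{p_5}5\Big)s^2F_\beta'(s)+\frac2\beta\Big(\frac{p_4^2}8-\frac{p_5}5\Big)F_\beta''(s)+O(p_4^3+p_6);
\end{equation}
see Section \ref{sec:lower}. If $V=0$ then $p_m=N^{1-m/3}$, and the correction is $N^{-2/3}\big(\frac1{20}s^2F_\beta'-\frac3{20\beta}F_\beta''\big)$. For $\beta=1,2$ this is the first correction in \cite{Bor}.
\end{enumerate}

\section{DBM calculations}\label{sec:dbm}

We first pass to edge coordinates. The particles $x_j=(\lambda_j(t)-E)/\sigma$ have the law of the solution of
\begin{equation}\label{e:x}
\dd x_j=\theta^{-1/2}\dd B_j+\sum_{l\ne j}\frac{\dd t}{x_j-x_l},\qquad\text{started from the points}\quad v_i=-p_1-\frac{p_2}{a_i},
\end{equation}
at time $p_2$. This defines a law $\pp_a$ for every finite vector $a$ with nonzero entries, and $i_0=\#\{i:a_i<0\}$. Until Section \ref{sec:lower} we write $t=p_2$. We say that $a$ is \emph{$L$-small} if $p_3=1$ and $p_4\le L^{-400}$. In that case
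\begin{equation}\label{e:small}
\sum_i|a_i|^m\le L^{-100m}\quad(m\ge4),\qquad t\ge\frac1{\max_i|a_i|}\ge L^{100}.
\end{equation}

\subsection{Observables and fields}

We need test functions that make sense for any number of particles. Let $\TT=\rr\cup\{\infty\}$ be the circle with coordinate $\arctan y$. A configuration $x$ is a finite multiset in $\TT$. We write $x+u$ and $x-u$ for the result of adding or removing the point $u$. Fix a smooth nondecreasing $h$ with $h=0$ on $(-\infty,0]$ and $h=1$ on $[1,\infty)$.

\begin{defn}
An observable is a complex function $\Phi(x,s,b)$ of a configuration and of parameters $s\in\rr$, $b=(b_0,b_1)\in\rr^2$, which is smooth on $\TT^N\times\rr^3$ for every $N\ge0$ and satisfies
\begin{equation}\label{e:adm}
\Phi(x+u,s,b)=\Phi\big(x,s,b+(u^{-1},u^{-2})\big)+O(u^{-3}),\qquad u\to\infty .
\end{equation}
A field is a jointly smooth function $f(y;x,s,b)$, $y\in\TT$, which is an observable for each $y$ and vanishes at $y=\infty$.
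\end{defn}

Condition \eqref{e:adm} is an identity between Taylor coefficients in $1/u$. No uniformity is required, and it may be differentiated in the other variables. Examples of observables are $s$, the functions
\[
q(z)=b_0+b_1z+\sum_{u\in x}\frac1{u-z},\qquad z\notin\rr,
\]
and smooth functions of finitely many observables. A smooth function of $x$ alone which depends only on the particles in a compact interval of $\rr$ is also an observable, and we call it \emph{local}.

We usually omit $s$ and $b$. We write $f_j=f(x_j;x-x_j)$ and $\Tr f=\sum_jf_j$. The product $\Phi f$ is the field $\Phi(x+y)f(y;x)$. With $\nabla=\del_y+h'(y)\del_s$, define
\begin{align*}
(\del\Phi)(y;x)&=\nabla\,\Phi(x+y),\\
(Rf)(x)&=-\lim_{y\to\infty}yf(y;x),\\
(Xf)(y;x)&=yf(y;x)+(Rf)(x+y),\\
(Df)(y;x)&=\theta^{-1}\nabla f(y;x)+\sum_{u\in x}\frac{f(y;x)-f(u;x-u+y)}{y-u}.
\end{align*}
Here $D$ is the Dunkl operator in the variable $y$. Finally, let
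\[
B=b_0+b_1X,\qquad T=D-B,\qquad H_j=RT^j\del .
\]

\begin{lem}\label{l:alg}
The operator $\del$ maps observables to fields, $R$ maps fields to observables, and $X,T$ map fields to fields. Moreover,
\begin{gather}
R\del=0,\qquad RT=\Tr-RB,\qquad TX-XT=\fc+\theta^{-1}\del R,\label{e:alg}\\
RX\del=\del_{b_0},\qquad RX^2\del=2\del_{b_1}.\label{e:bder}
\end{gather}
\end{lem}

\begin{proof}
If $y=\tan\alpha$ and $u=\tan\alpha'$, then $(y-u)^{-1}=\cos\alpha\cos\alpha'/\sin(\alpha-\alpha')$. The numerators in $Df$ vanish at $y=u$. So each quotient is smooth, and vanishes when $y$ or $u$ is $\infty$. Also $Rf=\del_\alpha f|_{\alpha=\pi/2}$, and $Xf$ is smooth and vanishes at $y=\infty$. Clearly $\del$, $R$ and $X$ preserve \eqref{e:adm}. When a point $u$ is added to $x$, the sum in $Df$ gains the term
\[
\frac{f(y;x+u)-f(u;x+y)}{y-u}=-u^{-1}f(y;x+u)-u^{-2}(Xf)(y;x)+O(u^{-3}).
\]
This is the effect of replacing $b$ by $b+(u^{-1},u^{-2})$ in the operator $-B$. Hence $T$ preserves \eqref{e:adm}.

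We have $\del\Phi=O(y^{-2})$, so $R\del=0$. Letting $y\to\infty$ in $Df$ gives $RD=\Tr$. Applying $D$ to the two terms of $Xf$ gives
\[
DXf=yDf+\theta^{-1}f+\big[(\Tr f)(x+y)-f\big]+\theta^{-1}\del Rf,
\]
while $XDf=yDf+(\Tr f)(x+y)$. This proves \eqref{e:alg}. By \eqref{e:adm},
\[
X\del\Phi=y\,\del\Phi=-y^{-1}\del_{b_0}\Phi-y^{-2}(2\del_{b_1}+\del_{b_0}^2)\Phi+O(y^{-3}).
\]
Thus $RX\del\Phi=\del_{b_0}\Phi$. As $(\del_{b_0}\Phi)(x+y)=\del_{b_0}\Phi+y^{-1}\del_{b_0}^2\Phi+O(y^{-2})$, we get $X^2\del\Phi=-2y^{-1}\del_{b_1}\Phi+O(y^{-2})$. This proves \eqref{e:bder}.
\end{proof}

Let $U=\{\Psi\in O\}$, where $\Psi$ is a finite tuple of observables and $O$ is open. We say that a field vanishes on $U$ if $f(y;x)=0$ whenever $x+y\in U$. The operators $\del,R,X,T$ preserve vanishing on $U$. For $R$ this holds because $x\in U$ implies $x+y\in U$ for $y$ near $\infty$, and the other cases then follow from the definitions. We refer to this property as \emph{locality}.

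Let $\|\cdot\|_m$ be the supremum of all partial derivatives of order at most $m$ in $s$ and in the circle coordinates of $y$ and the $x_j$. The supremum is over all $N$, $y$, $x$, $s$ and all $b$ with $0\le b_1\le1$. The following estimate is the reason that our results do not depend on $N$.

\begin{lem}\label{l:norm}
We have $\|\del\Phi\|_m\le C_m\|\Phi\|_{m+1}$ and $\|Rf\|_m+\|Xf\|_m\le C_m\|f\|_{m+1}$. If $Q\ge1$ and $f$ vanishes on $\{|q(\ii)|>Q\}$, then $\|Tf\|_m\le C_mQ\|f\|_{m+3}$.
\end{lem}

\begin{proof}
Only the last bound needs an argument. Put
\[
\mathcal K(y,u;x)=\frac{f(y;x+u)-f(u;x+y)}{y-u}+\frac{u}{1+u^2}f(y;x+u).
\]
This function is smooth, and its derivatives of order at most $m+2$ are $O(\|f\|_{m+3})$. It vanishes to second order at $u=\infty$. So its derivatives of order at most $m$ in variables other than $u$ are $O(\|f\|_{m+3}/(1+u^2))$. With $q$ evaluated at $x$,
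\[
Tf=\theta^{-1}\nabla f-\re[q(\ii)]\,f-b_1Xf+\sum_{u\in x}\mathcal K(y,u;x-u).
\]
By locality we only need to consider points where $|q(\ii)|\le Q+1$. There $\sum_u(1+u^2)^{-1}\le\im q(\ii)\le Q+1$. The derivatives of $q(\ii)$ of positive order are bounded. A derivative of order $m$ acts on the variable $u$ in at most $m$ terms of the sum. The claim follows.
\end{proof}

Define
\[
w=\frac{q(\ii L)}{\sqrt{\ii L}},\qquad \cG=\{|w-1|\le1/2\}.
\]
On $\cG$ we have
\begin{equation}\label{e:count}
\frac15L^{3/2}\le L\im q(\ii L)=b_1L^2+\sum_j\frac{L^2}{L^2+x_j^2}\le2L^{3/2}.
\end{equation}
For $b_1\ge0$, the inequality $|u-\ii|\ge|u-\ii L|/L$ gives $|q(\ii)-q(\ii L)|\le L\im q(\ii L)$. Hence $|q(\ii)|\le L^2$ on $\cG$.

\begin{defn}
A family of observables or fields, depending on $L$, is tame of order $A$ if its members vanish on $\cG^c$ and satisfy $\|\cdot\|_m\le C_mL^{A+20m}$ for all $m\ge0$.
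\end{defn}

By Lemma \ref{l:norm}, the operators $\del,R,X$ raise the order by at most $20$, and $T$ raises it by at most $62$. In particular,
\begin{equation}\label{e:order}
H_j\text{ raises the order by at most }80j,\qquad j\ge3 .
\end{equation}
Fix a smooth function $0\le\chi\le1$ of $w$ which equals $1$ for $|w-1|\le1/4$ and $0$ for $|w-1|\ge1/2$. The derivatives of $w$ of order $m\ge1$ are $O(L^m)$, so $\chi$ is tame of order $0$.

\subsection{Differentiation}

Under $\pp_a$ we always evaluate observables and fields at
\[
s=\sum_jh(x_j)-i_0,\qquad b=\Big(\frac{p_1}t,\frac1t\Big).
\]
Then $(\del\Phi)_j$ is the total derivative of $\Phi$ in $x_j$.

Fix $i$. By Lemma \ref{l:border} we may realize $x$ through
\begin{equation}\label{e:border}
\Big(z-d-t\sum_l\frac{\gamma_l}{z-x_l'}\Big)^{-1}=\frac{\prod_l(z-x'_l)}{\prod_j(z-x_j)}=\sum_j\frac{r_j}{z-x_j}.
\end{equation}
Here $x'$ is the system with the starting point $v_i$ removed, $d$ is Gaussian with mean $v_i$, and the $\gamma_l$ are gamma variables. The residues $r_j$ are positive, have sum $1$, and equal $\del x_j/\del d$. Define
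\[
\mu_i(f)=t\,\ee\sum_jr_jf_j .
\]

\begin{lem}\label{l:mu}
For every field $f$,
\begin{equation}\label{e:mu}
\mu_i(f)=a_i\,\ee_a[Rf]+a_i\,\mu_i(Tf).
\end{equation}
If $a$ is $L$-small and $f$ vanishes on $\cG^c$, then $|\mu_i(f)|\le CL^2\|f\|_2$.
\end{lem}

\begin{proof}
Condition on $x'$. As a function of $x_j$, the product of $r_j$ and the density \eqref{e:cond} is proportional to $\prod_l|x_j-x_l'|^\theta e^{-\theta(x_j-v_i)^2/2t}$. This vanishes at both ends of the range of $x_j$. Integration by parts gives
\[
\ee[r_j(x_j-v_i)f_j]=t\,\ee\Big[\theta^{-1}r_j\del_{x_j}f_j+r_jf_j\sum_l\frac1{x_j-x_l'}\Big].
\]
Comparing constant terms at $z=x_j$ in the last equality of \eqref{e:border}, we find
\[
r_j\sum_l\frac1{x_j-x'_l}=\sum_{l\ne j}\frac{r_j+r_l}{x_j-x_l}.
\]
Summing over $j$ therefore gives $\mu_i((y-v_i)f)=t\mu_i(Df)$. Now substitute $v_i=-p_1-t/a_i$ and $x_jf_j=(Xf)_j-Rf$. This is \eqref{e:mu}.

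For the bound, note that $f_j=(Rf)(x)/(\ii-x_j)+O(\|f\|_2/(1+x_j^2))$. Let $c_l=L^2/(L^2+x_l'^2)$. Taking the imaginary part of the bracket in \eqref{e:border} at $z=\ii$, we get
\[
t\Big|\sum_jr_jf_j\Big|\le Ct\|f\|_2\Big|\sum_j\frac{r_j}{\ii-x_j}\Big|\le\frac{CL^2\|f\|_2}{\sum_l\gamma_lc_l}.
\]
The left side vanishes off $\cG$. On $\cG$, interlacing and \eqref{e:count} give $\sum_lc_l\ge L^{3/2}/6$. For any $x'$ with this property, since $0\le c_l\le1$,
\[
\ee\Big[\frac1{\sum_l\gamma_lc_l}\,\Big|\,x'\Big]=\int_0^\infty\prod_l\Big(1+\frac{c_lu}\theta\Big)^{-\theta}\dd u\le\int_0^\infty\Big(1+\frac u\theta\Big)^{-\theta\sum_lc_l}\dd u\le1 .\qedhere
\]
\end{proof}

The following identity is the basis of the paper. It does not require $p_3=1$.

\begin{prop}\label{p:der}
For every observable $\Phi$ and every $m\ge3$,
\begin{equation}\label{e:der}
\del_{a_i}\ee_a\Phi=a_i\,\mu_i(T^3\del\Phi)=\sum_{j=3}^ma_i^{j-1}\ee_a[H_j\Phi]+a_i^{m-1}\mu_i(T^{m+1}\del\Phi).
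\end{equation}
\end{prop}

\begin{proof}
Let $g=\del\Phi$, so that $Rg=0$. Regard $\ee\Phi$ as a function of independent variables $v,t,b$. Its derivative in $v_l$ is $\mu_l(g)/t$. Its derivative in $t$ is $\frac12\ee\Tr Dg$, because $\frac12\Tr D\del$ is the generator of \eqref{e:x}. Its derivatives in $b$ are given by \eqref{e:bder}. Translation invariance and Brownian scaling give
\[
\frac1t\sum_l\mu_l(g)=\ee\Tr g,\qquad \frac1t\sum_lv_l\mu_l(g)+t\,\ee\Tr Dg=\ee\Tr Xg .
\]
Since $t/a_l=-v_l-p_1$, it follows that $\sum_l\mu_l(g)/(ta_l)=\ee\Tr Tg$. Next,
\[
\del_{a_i}v_l=-1-\frac{2a_i}{a_l}+\delta_{il}\frac t{a_i^2},\qquad \del_{a_i}t=2a_i,\qquad \del_{a_i}b=(b_1-2a_ib_0b_1,\,-2a_ib_1^2).
\]
The chain rule yields
\[
\del_{a_i}\ee_a\Phi=a_i^{-2}\mu_i(g)-\ee[\Tr g-RBg]-a_i\,\ee[\Tr Tg-\Tr Bg+RB^2g].
\]
By \eqref{e:alg} the first bracket is $RTg$. Also $\Tr Bg-RB^2g=RTBg=RBTg$, so the second bracket is $RT^2g$. Three applications of \eqref{e:mu} give
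\[
a_i^{-2}\mu_i(g)=\ee[RTg]+a_i\ee[RT^2g]+a_i\mu_i(T^3g).
\]
This proves the first equality. The second follows by iterating \eqref{e:mu}.
\end{proof}

\subsection{Interpolation}

Let $a$ be $L$-small and let $n=2^L$. For $0\le\tau\le1$ define
\[
a(\tau)=(\tau a_1,\dots,\tau a_N,\omega,\dots,\omega),\qquad \omega=\Big(\frac{1-\tau^3}n\Big)^{1/3},
\]
where $\omega$ is repeated $n$ times and zero entries are deleted. Each $a(\tau)$ is $L$-small. We write $\pp_\tau$ for $\pp_{a(\tau)}$, and keep the notation $p_m$ for the power sums of $a$. Then $\pp_1=\pp_a$, and $\pp_0$ is the Gaussian $\beta$-ensemble of size $n$ in edge coordinates. Under $\pp_0$,
\begin{equation}\label{e:gauss}
t=n^{1/3},\qquad v_i=-2n^{2/3},\qquad b=(n^{1/3},n^{-1/3}).
\end{equation}

\begin{prop}\label{p:int}
Let $\Phi$ be tame of order $A$ and fix $m\ge7$. Then for $0\le\tau\le1$,
\begin{equation}\label{e:int}
\ee_\tau\Phi=\ee_0\Phi+\sum_{j=4}^mp_j\int_0^\tau u^{j-1}\ee_u[H_j\Phi]\,\dd u+O(L^{A-20m}).
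\end{equation}
\end{prop}

\begin{proof}
When an entry of $a(\tau)$ tends to zero, its starting point tends to $+\infty$ if the entry is negative and to $-\infty$ if it is positive. In the first case the escaping particle contributes $1$ to both $\sum_jh(x_j)$ and $i_0$, and in the second it contributes to neither. By Lemma \ref{l:remove} and \eqref{e:adm}, $\ee_\tau\Phi$ is continuous on $[0,1]$.

For $0<\tau<1$ we apply \eqref{e:der}. We have $n\omega^2\dot\omega=-\tau^2$, so the term $j=3$ cancels. For $j\ge4$,
\[
\sum_i\dot a_i(\tau)a_i(\tau)^{j-1}=\tau^{j-1}p_j+O(n^{-1/3}),\qquad \sum_i|\dot a_i(\tau)||a_i(\tau)|^{m-1}\le L^{-100m}+n^{-1/3}.
\]
By Lemma \ref{l:mu}, $|\mu_i(T^{m+1}\del\Phi)|\le CL^{A+124+62m}$. Since $124-38m\le-20m$ and $n^{-1/3}$ is negligible, the claim follows.
\end{proof}

By \eqref{e:small} and \eqref{e:order}, each factor $p_jH_j$ lowers the order by $20j$. Iterating \eqref{e:int}, we obtain
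\begin{equation}\label{e:iter}
\ee_a\Phi=\sum_{|\pi|\le m}p_\pi\,\ee_0[H_\pi\Phi]+O(L^{A-20m}),\qquad
H_\pi=\sum\frac{H_{j_r}\cdots H_{j_1}}{j_r(j_r+j_{r-1})\cdots(j_r+\dots+j_1)} .
\end{equation}
The last sum is over the distinct orderings $(j_1,\dots,j_r)$ of $\pi$, and $H_\emptyset=1$.

\subsection{Proof of Theorems \ref{t:be} and \ref{t:exp}}

We need three further results, proved in the next three sections. With the convention $x_0=+\infty$, let
\[
U=\big\{|w-1|<\tfrac14,\quad x_{i_0}>3L,\quad x_{i_0+1}<L,\quad x_{i_0+k}>-L\big\}.
\]

\begin{prop}\label{p:ll}
Uniformly in $L$-small $a$, the event $U$ holds with overwhelming $\pp_a$-probability.
\end{prop}

For a function $F$ on $\rr^k$ and $\delta\in\rr$, let $F_\delta(x)=F(x_1+\delta,\dots,x_k+\delta)$.

\begin{prop}\label{p:smooth}
For each $L$ there is a linear map $F\mapsto\widetilde F$, from bounded Borel functions on $\rr^k$ to local observables, with the following properties.
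\begin{enumerate}
\item For $j\ge0$, the observable $\chi\,\del_\delta^j\widetilde{F_\delta}$ is tame of order $2+20j$, uniformly in $\delta$ and $|F|\le1$. If $F\in C_c^\infty(\rr^k)$, then $\del_\delta^j\widetilde{F_\delta}|_{\delta=0}=\widetilde{\cL_0^jF}$.
\item The difference $\ee_a[\chi\widetilde F]-\ee_aF(x_{i_0+1},\dots,x_{i_0+k})$ is negligible, uniformly in $L$-small $a$ and $|F|\le1$.
\item For fixed $F\in C_c^\infty(\rr^k)$ and $\cL\in\fL$, we have $\ee_0[\one_U\cL\widetilde F]\to\sA(\cL F)$ as $L\to\infty$.
\end{enumerate}
\end{prop}

\begin{prop}\label{p:coef}
For each $\pi$ there is $\cQ_\pi\in\fL$, depending only on $\pi$ and $\beta$, such that $\ee_0[H_\pi(\chi\Phi)]-\ee_0[\one_U\cQ_\pi\Phi]$ is negligible whenever $\Phi$ is local and $\chi\Phi$ is tame. One can take $\cQ_\emptyset=1$ and
\[
\cQ_{(4)}=-\frac\fc2\cL_0,\qquad \cQ_{(5)}=\frac{\cL_2-\theta^{-1}\cL_0^2}5,\qquad \cQ_{(4,4)}=-\frac14\cL_2+\frac{\theta^{-1}+\fc^2}8\cL_0^2 .
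\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:exp}]
Let $\pi\setminus4^j$ be $\pi$ with $j$ parts equal to $4$ removed. Summing over the $j\ge0$ for which this is possible, define
\[
\sA^L_\pi(F)=\sum_j\frac{\kappa^j}{j!}\,\ee_0\Big[H_{\pi\setminus4^j}\big(\chi\,\del_\delta^j\widetilde{F_\delta}|_{\delta=0}\big)\Big],\qquad
\cP_\pi=\sum_j\frac{\kappa^j}{j!}\cQ_{\pi\setminus4^j}\cL_0^j .
\]
The functional $\sA_\pi^L$ does not depend on $a$, and its norm is at most a power of $L$. Since $\kappa_\beta=\fc/2$, the first operators $\cP_\pi$ are as stated.

Apply Proposition \ref{p:smooth} to $F_\delta$ with $\delta=\kappa p_4$, expand in $\delta$ by Taylor's formula, and apply \eqref{e:iter} to each term. For fixed $m\ge7$ we get, uniformly in $L$-small $a$ and $|F|\le1$,
\begin{equation}\label{e:expL}
\ee_aF(Y^\kappa)=\sum_{|\pi|\le m}p_\pi\sA_\pi^L(F)+O(L^{2-20m}).
\end{equation}

We now remove the dependence of the coefficients on $L$. Fix $\pi'$ and $m\ge\max(7,|\pi'|)$. The polynomials $p_\pi(\alpha)$ with $|\pi|\le m$, in the variables $\alpha\in\rr^m$, are linearly independent. So there are finitely many $\alpha^\nu\in(0,1)^m$ and $e_\nu\in\rr$ with $\sum_\nu e_\nu p_\pi(\alpha^\nu)=\delta_{\pi\pi'}$ for all these $\pi$. Put $\eps=(2L)^{-100}/(2m)$. Let $a^\nu$ consist of $\eps\alpha^\nu$ and $2^L$ further equal entries, chosen so that $p_3=1$. Then $a^\nu$ is both $L$-small and $2L$-small, and $p_j(a^\nu)=\eps^jp_j(\alpha^\nu)+O(2^{-L/3})$ for $j\ge4$. By \eqref{e:expL}, for both $L'=L$ and $L'=2L$,
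\begin{equation}\label{e:cauchy}
\sA^{L'}_{\pi'}(F)=\eps^{-|\pi'|}\sum_\nu e_\nu\,\ee_{a^\nu}F(Y^\kappa)+O(L^{100|\pi'|+2-20m}).
\end{equation}
As $m$ is arbitrary, $\|\sA_{\pi'}^L-\sA_{\pi'}^{2L}\|$ is negligible. Hence $\sA^L_{\pi'}$ converges in norm to a limit $\sA_{\pi'}$, with negligible error. By \eqref{e:cauchy}, $\sA_{\pi'}$ is a norm limit of absolutely continuous finite signed measures, and so is one itself. Propositions \ref{p:smooth} and \ref{p:coef} show that $\sA_{\pi'}(F)=\sA(\cP_{\pi'}F)$ for $F\in C_c^\infty(\rr^k)$.

We may therefore replace $\sA_\pi^L$ by $\sA_\pi$ in \eqref{e:expL}. In proving \eqref{e:exp} we may assume that $p_4$ is below any given constant. Take the largest power of two $L$ with $p_4\le L^{-400}$, and take $m$ so large that the error in \eqref{e:expL} is $O(p_4^K)$ and $m\ge4K$. It remains to discard the terms with $\wt\pi\ge K$. Let $\rho=\max\{p_4,(\sum_i|a_i|^{K+3})^{1/K}\}\le1$. By H\"older's inequality $\sum_i|a_i|^j\le\rho^{j-3}$ for $4\le j\le K+3$. For larger $j$ we have $\sum_i|a_i|^j\le\rho^K$. Thus $|p_\pi|\le\rho^K$ whenever $\wt\pi\ge K$.
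\end{proof}

Theorem \ref{t:be} is trivial for $p_4>1$. Otherwise it is the case $K=2$, $\kappa=\kappa_\beta$ of Theorem \ref{t:exp}.

\section{Local law along the interpolation}\label{sec:ll}

In this section we prove Proposition \ref{p:ll}. For $c\in\rr$ consider the observable
\[
\mathcal N_c=s+\sum_j\big(h(x_j-c)-h(x_j)\big).
\]
Under $\pp_a$ it equals $\sum_jh(x_j-c)-i_0$. For fixed $0<\eps\le1/4$ let
\[
U_\eps=\big\{|w-1|<\eps,\quad \mathcal N_{3L}>-\eps,\quad \mathcal N_{L-1}<\eps,\quad \mathcal N_{-L}>k-\eps\big\}.
\]
As an event, $U_\eps$ is contained in $U$.

\begin{lem}\label{l:gauss}
The event $U_\eps$ holds with overwhelming $\pp_0$-probability.
\end{lem}

\begin{proof}
Let $m_n$ be the empirical Stieltjes transform of the points $2+n^{-2/3}x_j$, and $m_{\rm sc}$ that of the semicircle law on $[-2,2]$. By \cite[Theorem 1.1, Remark 1.3 and Corollary 1.6]{BMP}, for all $r\ge1$, all $\eta>0$ below a constant, and $0\le u\le n^{2/3}$,
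\[
\ee_0|(m_n-m_{\rm sc})(2+\ii\eta)|^r\le C_r(n\eta)^{-r},\qquad \pp_0[x_1>u]\le Ce^{-cu^{3/4}}.
\]
By \eqref{e:gauss}, $q(z)=n^{-1/3}z+n^{1/3}(1+m_n(2+n^{-2/3}z))$. Hence, for each given $\ell\asymp L$, we have $|q(\ii\ell)-\sqrt{\ii\ell}|\le1$ with overwhelming probability. Since $i_0=0$, this and the tail bound give the first three conditions.

For the last condition take $\ell=L/200$, and let $S(\eta)=\sum_j(x_j^2+\eta^2)^{-1}$. With overwhelming probability $S(\eta)=(1+o(1))(2\eta)^{-1/2}$ for $\eta=\ell$ and $\eta=100\ell$. The particles outside $[-L/2,L/2]$ contribute at most $2S(100\ell)\le S(\ell)/2$ to $S(\ell)$. So this interval contains at least $\ell^2S(\ell)/2\ge k$ particles.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ll}]
Let $\Pi(\eps)=\sup_{0\le\tau\le1}\pp_\tau[U_\eps^c]$ and fix $\eps<\eps'\le1/4$. Let $\Phi$ be a product of smooth cutoff functions of $w$, $\mathcal N_{3L}$, $\mathcal N_{L-1}$ and $\mathcal N_{-L}$, with $\one_{U_\eps}\le\Phi\le\one_{U_{\eps'}}$. The derivatives of order $m\ge1$ of these four observables are $O(L^{2m})$, so $\Phi$ is tame of order $0$. By locality $H_j\Phi$ vanishes on $U_\eps$. Therefore $|p_j\ee_\tau H_j\Phi|\le CL^{-20j}\Pi(\eps)$ for $j\ge4$. By \eqref{e:int} and Lemma \ref{l:gauss},
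\[
\Pi(\eps')\le C_mL^{-80}\,\Pi(\eps)+C_mL^{-20m}.
\]
Iterating along $m+1$ fixed values of $\eps$ ending at $1/4$ gives $\Pi(1/4)=O(L^{-20m})$. As $m\ge7$ is arbitrary, the proof is complete.
\end{proof}

\section{Smoothing calculations}\label{sec:smooth}

In this section we prove Proposition \ref{p:smooth}. We isolate a cluster of particles between two gaps, and smooth $F$ by running the DBM of the cluster for a short time.

\subsection{Construction of the smoothed observable}

For $1\le r\le L^2$ let $c_r=-2L+(r-\frac12)/L$ and $I_r=(c_r,2L)$. Let $x^r$ be the configuration of the particles in $I_r$, and $M$ their number. Take a smooth $0\le\zeta\le1$ which vanishes on $[-\frac14,\frac14]$ and equals $1$ outside $(-\frac12,\frac12)$. Define
\[
\omega_r=\prod_j\zeta(L(x_j-c_r))\,\zeta(L(x_j-2L)),\qquad \psi_r=\omega_r\prod_{r'<r}(1-\omega_{r'}).
\]
The Euclidean derivatives of $\psi_r$ of order $m$ are $O(L^{3m})$.

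We regard $F$ as a symmetric function of $M$ particles, by evaluating it at the $k$ largest and setting it to zero if $M<k$. By \eqref{e:count}, on $\cG$ there are $O(L^{3/2})$ particles in $[-4L,4L]$. In particular $M\le L^2$ there. On $U$ it also follows that some $\omega_r$ equals $1$, so that
\begin{equation}\label{e:part}
\sum_r\psi_r=1,\qquad F(x^r)=F(x_{i_0+1},\dots,x_{i_0+k})\quad\text{for all }r .
\end{equation}

By \cite[Chapter VI, Section 3.2]{St} there is a rapidly decreasing continuous function $\varrho$ on $[1,\infty)$ with $\int\varrho=1$ and $\int u^m\varrho(u)\dd u=0$ for all integers $m\ge1$. Let $P_u$ be the semigroup of the equation in \eqref{e:x} with $M$ particles. Define
\[
S=\int_1^\infty\varrho(u)P_{uL^{-20}}\,\dd u,\qquad \widetilde F=\sum_r\psi_r\cdot(SF)(x^r).
\]
By Lemma \ref{l:heat}, the Euclidean derivatives of $SF$ of order $m$ are $O(L^{10m}\|F\|_\infty)$, uniformly in $M$. The function $\psi_r$ vanishes when a particle is near an endpoint of $I_r$. So $\widetilde F$ is smooth, and depends only on the particles in $[-3L,3L]$. Passing to circle coordinates costs a factor $O(L^2)$ per derivative. The operator $S$ commutes with translations, so each derivative in $\delta$ costs a factor $O(ML^{10})$. This proves the first assertion of Proposition \ref{p:smooth}.

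\subsection{Regularity of the conditional density}

\begin{lem}\label{l:cluster}
Let $a$ be $L$-small. Let $\Theta$ be a smooth symmetric function of $x$ whose Euclidean derivatives of order $m\ge0$ are $O(L^{A+3m})$, with $A$ fixed. Assume that $\Theta$ vanishes off $\cG$, and whenever a particle is within $1/(4L)$ of an endpoint of $I_r$. Then
\[
\ee_a\big[\Theta\cdot\big(\cL(SF-F)\big)(x^r)\big]
\]
is negligible in each of the following two cases: uniformly in $|F|\le1$ when $\cL=1$, and for fixed $F\in C_c^\infty(\rr^k)$ and $\cL\in\fL$.
\end{lem}

\begin{proof}
List the particles in uniformly random order. By Lemma \ref{l:density}, $x$ is the first component of a pair $(x,\eta)\in\rr^N\times\rr^N$ with law proportional to
\[
|\Delta(x)|^\beta e^{\langle x,\eta\rangle-\theta|x|^2/2t}\,\dd x\,\mathsf m(\dd\eta),
\]
for a probability measure $\mathsf m$. We first bound the effective external fields
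\[
\phi_j=\eta_j-\beta\sum_{l\ne j,\ |x_l|>4L}\frac1{x_l}.
\]
Let $\mathcal B_j$ be the event that $|\phi_j|>L^2$ and $\sum_{l\ne j}L^2/(L^2+x_l^2)\le2L^{3/2}$. It does not involve $x_j$. On $\mathcal B_j$, the conditional density of $x_j$ at $y\in[-3L,3L]$ is proportional to
\[
\exp\big(\phi_jy+O(L^{3/2})\big)\prod_{l\ne j,\ |x_l|\le4L}|y-x_l|^\beta .
\]
The product has $O(L^{3/2})$ factors. It is at most $\exp(CL^{3/2}\log L)$. It is at least $\exp(-CL^{3/2}\log L)$ unless $y$ is within $1/L$ of a particle, which excludes a set of measure $O(L^{1/2})$. Comparing $[-2L,2L]$ with whichever of the intervals $\pm[5L/2,3L]$ has the sign of $\phi_j$, we get
\[
\pp[\mathcal B_j,\ |x_j|\le2L]\le e^{-L^3/3}\,\pp[\mathcal B_j,\ |x_j|\le3L].
\]
At most $L^2$ of the events on the right can occur together. Moreover, the integrand in the lemma is bounded by a power of $L$. So at negligible cost we may insert the indicator that $|\phi_j|\le L^2$ for all particles in $I_r$.

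Now condition on $\eta$, on the set $\mathcal J$ of labels of the particles in $I_r$, and on the remaining particles. These data determine the indicator. We may assume that it equals $1$, and that $\Theta$ does not vanish identically as a function of $x^r$. Then $M\le L^2$. The remaining particles obey the upper bound in \eqref{e:count} and are at distance at least $1/(4L)$ from $I_r$. After symmetrization, the conditional density on $I_r^M$ is $\varpi|\Delta|^\beta$, where $\varpi$ is a constant times the symmetrization of $\exp\sum_{j\in\mathcal J}W_j(x_j)$, and
\[
W_j(y)=\eta_jy-\frac{\theta y^2}{2t}+\beta\sum_{l\notin\mathcal J}\log|y-x_l| .
\]
The preceding bounds give $|W_j^{(m)}|\le C_mL^{m+2}$ on $I_r$ for $m\ge1$. So the derivatives of $\varpi$ of order $m$ are $O(L^{3m}\varpi)$.

Call a smooth symmetric function $\rho$, compactly supported in $I_r^M$, \emph{$A$-regular} if its derivatives of each order $m\ge0$ are $O(L^{A+3m}\varpi)$. Then $\Theta\varpi$ is $A$-regular. The adjoint of $\cL_j$ in $L^2(|\Delta|^\beta\dd x)$ is
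\[
-\cL_j-j\sum_lx_l^{j-1}-\beta\sum_{l<l'}\frac{x_l^j-x_{l'}^j}{x_l-x_{l'}}.
\]
It has polynomial coefficients, so it raises $A$ by a bounded amount. In the second case of the lemma, $F$ and its images under $\fL$ are Lipschitz functions of the $M$ particles, and we may integrate by parts. In both cases, the conditional expectation is therefore $\int(SF-F)\rho|\Delta|^\beta$ for an $A'$-regular $\rho$, with $A'$ fixed.

We claim that the generator $\cA$ in \eqref{e:gen} raises $A'$ by at most $10$. It has at most $L^4$ terms, so it suffices to show that each costs a factor $O(L^6)$. This is clear for the Laplacian. For $(\del_j-\del_l)\rho/(x_j-x_l)$ it follows from the Leibniz rule where $|x_j-x_l|\ge L^{-3}$. Elsewhere, write the quotient as the average of $\frac12(\del_j-\del_l)^2\rho$ over the segment that exchanges $x_j$ and $x_l$. On this segment $\varpi$ varies by a bounded factor, and the claim follows.

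The semigroup is symmetric and contracts $L^1(|\Delta|^\beta\dd x)$. Hence
\[
\Big|\del_u^m\int(P_uF)\rho\,|\Delta|^\beta\Big|=\Big|\int F\,(P_u\cA^m\rho)\,|\Delta|^\beta\Big|\le C_m\|F\|_\infty L^{A'+10m}.
\]
Taylor's formula at $u=0$ and the moment conditions on $\varrho$ give $\int(SF-F)\rho|\Delta|^\beta=O(L^{A'-10m})$ for every $m$.
\end{proof}

\subsection{Proof of Proposition \ref{p:smooth}}

The first assertion was proved above. For the second, apply Lemma \ref{l:cluster} with $\Theta=\chi\psi_r$ and $\cL=1$, sum over $r$, and use \eqref{e:part} and Proposition \ref{p:ll}.

For the third, \eqref{e:part} and the Leibniz rule show that on $U$ the difference $\cL\widetilde F-(\cL F)(x_1,\dots,x_k)$ is a sum of $O(L^2)$ terms $(\cL'\psi_r)\cdot(\cL''(SF-F))(x^r)$, with $\cL',\cL''\in\fL$. On $\cG$ these terms are bounded by a power of $L$. So we may replace $\one_U$ by $\chi$ at negligible cost, and apply Lemma \ref{l:cluster} with $\Theta=\chi\cL'\psi_r$. Thus $\ee_0[\one_U\cL\widetilde F]-\ee_0(\cL F)(x_1,\dots,x_k)$ is negligible. The last expectation tends to $\sA(\cL F)$ because $n\to\infty$. \qed

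\section{Analysis of the coefficients}\label{sec:coef}

In this section we prove Proposition \ref{p:coef}. No observable or field here depends on $s$. We write $\Psi\simeq\Psi'$ if $\ee_0[\Psi-\Psi']$ is negligible.

\subsection{Loop equation}

\begin{lem}\label{l:loop}
For every tame field $f$ we have $RT^2f\simeq RXf$.
\end{lem}

\begin{proof}
The density of $\pp_0$ is proportional to $|\Delta(x)|^\beta\prod_je^{-\theta(x_j-v)^2/2t}$, with $v$ and $t$ as in \eqref{e:gauss}. Integration by parts gives
\[
\ee_0\Tr Df=\frac1t\,\ee_0\sum_j(x_j-v)f_j=\ee_0\big[b_1\Tr Xf-b_0^2Rf+2b_0\Tr f\big].
\]
Since $b_0b_1=1$, this says that $\ee_0\Tr Tf=\ee_0[b_0RTf+RXf]$. By \eqref{e:alg}, $RT^2f=\Tr Tf-b_0RTf-b_1RXTf$. Therefore $\ee_0RT^2f=\ee_0[RXf-b_1RXTf]$, and $b_1=n^{-1/3}$ is negligible.
\end{proof}

\subsection{The first coefficients}

By \eqref{e:alg},
\begin{equation}\label{e:comm}
XT^l=T^lX-l\fc\,T^{l-1}-\theta^{-1}\sum_{m=0}^{l-1}T^{l-1-m}\del RT^m .
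\end{equation}
For any tame observable $\Psi$, this identity, Lemma \ref{l:loop}, $R\del=0$ and \eqref{e:bder} give
\begin{equation}\label{e:H4}
H_4\Psi\simeq RXT^2\del\Psi=RT^2X\del\Psi-2\fc H_1\Psi\simeq2\del_{b_1}\Psi-2\fc H_1\Psi .
\end{equation}

Now let $\Psi=\chi\Phi$ with $\Phi$ local, and let $g=\del\Psi$. The field $\del\Phi$ has compact support in $y$, so
\begin{equation}\label{e:local}
RX^j\del\Phi=0,\qquad RTX^j\del\Phi=\cL_j\Phi,
\end{equation}
and $\cL_j\Phi$ is again local. By locality we may ignore $\chi$ on $U$, and tame observables contribute negligibly off $U$. In the formulas below, expressions in $\Phi$ are understood to be multiplied by $\one_U$.

First, \eqref{e:H4} gives $H_4\Psi\simeq-2\fc\cL_0\Phi$. Next, $RT^2g\simeq RXg\simeq0$ and $RT^3Xg\simeq RXTXg=RTX^2g-\fc RXg\simeq\cL_2\Phi$. So by \eqref{e:comm},
\begin{equation}\label{e:l}
RT^{3-l}XT^lg\simeq\cL_2\Phi-\theta^{-1}\one_{\{l\ge2\}}\cL_0^2\Phi,\qquad0\le l\le3 .
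\end{equation}
Only the term $m=1$ of the sum in \eqref{e:comm} contributes, because $Rg=0$ and $R\del=0$. The case $l=3$ gives $H_5\Psi\simeq(\cL_2-\theta^{-1}\cL_0^2)\Phi$.

The operator $H_1=\Tr\del-b_1\del_{b_0}$ generates the maps that translate all particles by $\delta$ and replace $b_0$ by $b_0-\delta b_1$. These maps commute with $\del$, $R$, $D$ and $B$. Hence $H_1$ commutes with $H_4$. Also $[\del_{b_1},T]=-X$, and $\del_{b_1}\Psi$ vanishes where $|w-1|<1/4$. Using \eqref{e:H4} for $H_4\Psi$ and for $H_1\Psi$, and then \eqref{e:l}, we get
\[
H_4^2\Psi\simeq-2\sum_{l=0}^3RT^{3-l}XT^lg-2\fc H_4H_1\Psi\simeq\big(-8\cL_2+4\theta^{-1}\cL_0^2+4\fc^2\cL_0^2\big)\Phi .
\]
Since $H_{(4)}=H_4/4$, $H_{(5)}=H_5/5$ and $H_{(4,4)}=H_4^2/32$, the three formulas in Proposition \ref{p:coef} follow.

\subsection{The general coefficient}

For a real polynomial $P$ define
\[
J_P=RP(X)\del,\qquad \Lambda_P=RTP(X)\del .
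\]
These are derivations, since $R$, $X$ and $RT$ commute with multiplication by observables. Let $\fU$ be the real unital algebra they generate. Let $\fV$ be the span of the operators $uRX^m$ and $uRTX^m$ with $u\in\fU$ and $m\ge0$. Then $\fU\fV$, $\fV X$ and $\fV\del R$ are contained in $\fV$, and $\fV\del\subset\fU$.

\begin{lem}\label{l:vir}
For $u=J_P$ or $u=\Lambda_P$ there is an operator $\hat u$ on fields which preserves tameness and has the following properties. The commutator $[\hat u,X]$ is a polynomial in $X$, the operators $R\hat u$ and $RT\hat u$ lie in $\fV$, and $uRT^2-RT^2(\hat u+Q(X))\in\fV$ for some polynomial $Q$.
\end{lem}

\begin{proof}
We may take $P(z)=z^j$, and we write $J_j$ and $\Lambda_j$. Let $u^\circ$ denote $u$ acting on $f(y;\cdot)$ at fixed $y$. Define
\[
\hat J_j=J_j^\circ,\qquad \hat\Lambda_j=\Lambda_j^\circ+X^j\nabla+\sum_{l+m=j-1}X^lJ_m^\circ .
\]
These operators preserve tameness, by locality and by Lemma \ref{l:norm} applied to $f(y;\cdot)$ and its derivatives in $y$.

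Let $G_z(y)=(z-y)^{-1}$ for $z\notin\rr$. It suffices to verify our operator identities on the fields $\Phi G_z$, where $\Phi$ is a polynomial in finitely many $q(\zeta)$, $\zeta\notin\rr$. Indeed, fix $b$. The value of any of our operators at an $N$-point configuration depends continuously on the restriction of $f$ to $\TT\times\TT^{N+C}$, in the $C^\infty$ topology. The fields $\Phi G_z$ span a dense subspace of these restrictions, because $1$ and the $G_z$ span a dense subspace of $C^\infty(\TT)$.

From the definitions, $X(\Phi G_z)=z\Phi G_z$ and
\[
T(\Phi G_z)=-q(z)\Phi G_z+\fc\,\Phi G_z^2+\theta^{-1}G_z\del\Phi .
\]
Hence $RT^l(\Phi G_z)=S_l\Phi$, where
\[
S_0=1,\qquad S_1=-q(z),\qquad S_2=q(z)^2+\fc\,q'(z)+\theta^{-1}\Lambda^z,\qquad \Lambda^z\Phi=\Tr(G_z\del\Phi).
\]
We write $q[z,\zeta]$, $P[z,z,\zeta]$ and so on for divided differences. Since $\del q(\zeta)=\del_\zeta G_\zeta$,
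\begin{equation}\label{e:onq}
J_Pq(\zeta)=P'(\zeta),\qquad \Lambda_Pq(\zeta)=-(Pq)'(\zeta),\qquad \Lambda^zq(\zeta)=\del_\zeta q[z,\zeta].
\end{equation}

Adding the point $y$ changes $q(\zeta)$ by $-G_\zeta(y)$. So \eqref{e:onq} gives $J_j^\circ(\Phi G_z)=(J_j\Phi)G_z$ and $\Lambda_j^\circ(\Phi G_z)=(\Lambda_j\Phi)G_z-G_zX^j\del\Phi$. Iterating $X(G_zf)=G_zXf-(Rf)G_z$ gives
\[
X^j(G_z\del\Phi)=G_zX^j\del\Phi-\sum_{l+m=j-1}z^l(J_m\Phi)G_z .
\]
As $\nabla(\Phi G_z)=G_z\del\Phi-\Phi\,\del_zG_z$, we conclude that
\[
\hat J_P(\Phi G_z)=(J_P\Phi)G_z,\qquad \hat\Lambda_P(\Phi G_z)=(\Lambda_P\Phi)G_z-\Phi\,\del_z(P(z)G_z).
\]
It follows that $[\hat J_P,X]=0$, $[\hat\Lambda_P,X]=P(X)$, and
\[
R\hat J_P=J_PR,\quad RT\hat J_P=J_PRT+RP'(X),\quad R\hat\Lambda_P=\Lambda_PR-RP'(X),\quad RT\hat\Lambda_P=\Lambda_PRT .
\]

For $RT^2$ we need two identities between derivations:
\begin{align*}
[J_P,\Lambda^z]&=J_{P'[z,\cdot]},\\
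[\Lambda_P,\Lambda^z]&=-\big(P(z)\del_z+2P'(z)\big)\Lambda^z+\Lambda_{P'[z,\cdot]+P[z,z,\cdot]}+q(z)J_{P[z,z,\cdot]} .
\end{align*}
It is enough to test them on $q(\zeta)$. The first is immediate from \eqref{e:onq}. The second is the $\zeta$-derivative of
\begin{multline*}
-(Pq)'[z,\zeta]+P(\zeta)q[z,\zeta,\zeta]+P(z)q[z,z,\zeta]+2P'(z)q[z,\zeta]\\
=P[z,z,\zeta]q(z)-\big(P'[z,\zeta]+P[z,z,\zeta]\big)q(\zeta),
\end{multline*}
which follows from $(Pq)'[z,\zeta]=(Pq)[z,z,\zeta]+(Pq)[z,\zeta,\zeta]$ and the Leibniz rule. With $P$ and $q$ evaluated at $z$, we obtain
\begin{align*}
(J_PRT^2-RT^2\hat J_P)(\Phi G_z)&=\big(2P'q+\fc P''+\theta^{-1}J_{P'[z,\cdot]}\big)\Phi,\\
\big(\Lambda_PRT^2-RT^2(\hat\Lambda_P-P'(X))\big)(\Phi G_z)&=\big(-\fc P''q+\theta^{-1}\Lambda_{P'[z,\cdot]+P[z,z,\cdot]}+\theta^{-1}qJ_{P[z,z,\cdot]}\big)\Phi .
\end{align*}
Finally, $q(z)J_Q\Phi=J_Q(q(z)\Phi)-Q'(z)\Phi$. So both right sides are combinations of terms $z^mu'\Phi$ and $z^mu'(q(z)\Phi)$ with $u'\in\fU$. These are the values of $u'RX^m$ and $-u'RTX^m$ on $\Phi G_z$.
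\end{proof}

\begin{proof}[Proof of Proposition \ref{p:coef}]
Lemma \ref{l:vir} shows that $\fV\hat u\subset\fV$. By induction on the length of a word, it also shows that every $u\in\fU$ satisfies $uRT^2=RT^2W+Z$, where $Z\in\fV$ and $W$ is a polynomial in $X$ and the operators $\hat J_P,\hat\Lambda_P$. By Lemma \ref{l:loop},
\[
uRT^2f\simeq(RXW+Z)f
\]
for all tame $f$, and $RXW+Z\in\fV$.

By \eqref{e:alg}, $\fV T$ lies in the span of $\fV$ and the operators $uRT^2X^m$. Hence for every $Z\in\fV$ there is $Z'\in\fV$ with $ZTf\simeq Z'f$ for all tame $f$. Apply this $j$ times, starting from $Z=uR$, and use $\fV\del\subset\fU$. We find that for every $u\in\fU$ there is $u'\in\fU$ with $uH_j\Psi\simeq u'\Psi$ for all tame $\Psi$. Removing the factors of $H_\pi$ one at a time from the left, we obtain $u_\pi\in\fU$ with $H_\pi\Psi\simeq u_\pi\Psi$.

Let $\cQ_\pi$ be obtained from $u_\pi$ by replacing each $J_j$ by $0$ and each $\Lambda_j$ by $\cL_j$. By \eqref{e:local} and locality, $u_\pi(\chi\Phi)=\cQ_\pi\Phi$ on $U$. Proposition \ref{p:ll} completes the proof.
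\end{proof}

\section{Lower bound and regular initial data}\label{sec:lower}

We use the tail estimates of \cite[Theorem 1.3]{RRV}: as $s\to\infty$,
\begin{equation}\label{e:tails}
\log(1-F_\beta(s))\sim-\tfrac23\beta s^{3/2},\qquad \log F_\beta(-s)\sim-\tfrac1{24}\beta s^3 .
\end{equation}
Take $k=1$ and $\kappa=\kappa_\beta$. The operators $\cL_0^2$ and $\cL_2$ are linear combinations of $\cP_{(5)}$ and $\cP_{(4,4)}$. By Theorem \ref{t:exp}, the distributions $F_\beta'''$ and $(s^2F_\beta')'$ are integrable functions. So $F_\beta\in C^2$, and $F_\beta''$ and $s^2F_\beta'$ have limits at $-\infty$. These limits vanish by \eqref{e:tails}. Evaluating \eqref{e:exp} with $K=3$ on half-lines now gives \eqref{e:cdf}.

\begin{proof}[Proof of Theorem \ref{t:lower}]
Let $G$ be the distribution function of $Y^{\kappa_\beta}$ and let $\eps=p_4^2+|p_5|$. If the theorem fails, there is a sequence of edge points obeying the second hypothesis, and of pairs $(u,v)$, along which
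\[
p_4\to0,\qquad \sup_s|G(s)-F_\beta(us+v)|=o(\eps).
\]
We have $p_6\le p_4^{1/4}M\eps$, so the error in \eqref{e:cdf} is $o(\eps)$. The two coefficients in \eqref{e:cdf} are an invertible linear function of $(p_4^2,p_5)$, so the larger of their absolute values is $\asymp\eps$.

By convergence of types, $d=|u-1|+|v|\to0$. For each $s$,
\[
F_\beta(us+v)-F_\beta(s)=((u-1)s+v)F_\beta'(s)+o(d).
\]
Compare this with \eqref{e:cdf}, divide by $d+\eps$ and pass to a subsequence. We obtain $QF_\beta'+\gamma F_\beta''=0$, where $Q$ is a polynomial of degree at most two, $\gamma\in\rr$, and $(Q,\gamma)\ne0$. If $\gamma=0$ then $F_\beta'=0$, which is absurd. Otherwise $F_\beta'$ is the exponential of a polynomial of degree at most three. Being integrable, it is Gaussian. This contradicts \eqref{e:tails}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:reg}]
Here $t$ is again the time in \eqref{e:dbm}. By \eqref{e:reg}, $tN^{-1}\sum_i(u-V_i)^{-2}\asymp tu^{-1/2}$ on $[2\eta_*,1/2]$. If $C$ is large, this function equals $1$ at some $\xi\asymp t^2$ in that interval. The $V_i>1$ contribute $O(1)$ to $N^{-1}\sum_i|\xi-V_i|^{-3}\asymp t^{-3}$. Hence $\sum_i(\xi-V_i)^{-3}\asymp Nt^{-3}$, so $\xi$ is an edge point and $\sigma\asymp N^{-2/3}$. By \eqref{e:reg} again,
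\[
p_4\asymp(N^{1/3}t)^{-1},\qquad \sum_i|a_i|^5\asymp(N^{1/3}t)^{-2}\asymp p_4^2 .
\]
Since $N^{1/3}t\ge C$, Theorems \ref{t:be} and \ref{t:lower} give the first claim. For $\kappa=0$, Theorem \ref{t:exp} gives $\|\Law(Y^0)-\sA-p_4\sA_{(4)}\|=O(p_4^2)$. If $\beta\ne2$ then $\sA_{(4)}\ne0$, because a probability measure cannot be invariant under translations. This gives the second claim.
\end{proof}

\appendix
\section{Transition density}\label{a:density}

Let $P_t$ be the semigroup of the equation in \eqref{e:x} with $N$ particles, acting on symmetric functions. On smooth symmetric functions with bounded derivatives, $\del_tP_t=P_t\cA$, where
\begin{equation}\label{e:gen}
\cA=\frac1{2\theta}\sum_j\del_j^2+\sum_{j<l}\frac{\del_j-\del_l}{x_j-x_l}.
\end{equation}
We quote two results, both valid for all $\beta>0$. For the first see \cite{BF,Ro1}, and \cite{Ro2} for the positivity. The second is the recursive construction in \cite[Appendix]{Fo}; for $\beta=1$ it amounts to adding a row and a column to a matrix.

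\begin{lem}\label{l:density}
Started from $v$, the particles at time $t$, in uniformly random order, have density
\[
C_{N,t}\,e^{-\theta(|v|^2+|x|^2)/2t}\,\mathsf B(\theta v/t,x)\,|\Delta(x)|^\beta .
\]
The multivariate Bessel function $\mathsf B$ is entire, and satisfies $\mathsf B(v,x)=\mathsf B(x,v)$ and $\mathsf B(cv,x)=\mathsf B(v,cx)$. Moreover, $\mathsf B(v,x)=\int e^{\langle x,\eta\rangle}\mathsf m_v(\dd\eta)$ for a compactly supported, permutation invariant probability measure $\mathsf m_v$.
\end{lem}

\begin{lem}\label{l:border}
Fix $i$. Let $x'$ be the $(N-1)$-particle system at time $t$ started from $(v_l)_{l\ne i}$. Let $d$ be Gaussian with mean $v_i$ and variance $t/\theta$, and let the $\gamma_l$ be gamma variables of shape $\theta$ and mean $1$, all of these being independent. Then the zeros of $z-d-t\sum_l\gamma_l/(z-x_l')$ have the law of the $N$-particle system at time $t$ started from $v$. Given $x'$ they interlace with $x'$, and have density proportional to
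\begin{equation}\label{e:cond}
\Delta(x)\prod_{j,l}|x_j-x_l'|^{\theta-1}\prod_je^{-\theta(x_j-v_i)^2/2t}.
\end{equation}
\end{lem}

We use the following two consequences.

\begin{lem}\label{l:remove}
Fix $N$. Suppose that $t$ tends to a positive limit, some of the $v_i$ tend to $+\infty$ or $-\infty$, and the others converge. Then, in distribution, the same numbers of particles tend to $+\infty$ and to $-\infty$, and the others converge to the system started from the finite limits.
\end{lem}

\begin{proof}
Add the diverging starting points one at a time by Lemma \ref{l:border}. At each step the new particles are the eigenvalues of a symmetric matrix with diagonal $(x',d)$. Its off-diagonal entries $\sqrt{t\gamma_l}$ lie in the last row and column and are tight, while $d$ diverges. By Weyl's inequality, the diverging diagonal entries give eigenvalues diverging in the same direction. By the Schur complement formula, the other eigenvalues approach the bounded entries of $x'$.
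\end{proof}

\begin{lem}\label{l:heat}
For symmetric $F$ with $|F|\le1$, all partial derivatives of $P_uF$ of order $m$ are bounded by $C_mu^{-m/2}$, with $C_m$ independent of $N$.
\end{lem}

\begin{proof}
In Lemma \ref{l:density}, write $\mathsf B$ as a Laplace transform in the starting point. This gives
\[
P_uF(v)=\int e^{-\theta|v-\eta|^2/2u}\,\varsigma_F(\dd\eta)
\]
with $|\varsigma_F|\le\varsigma_1$. Since $P_u1=1$, uniqueness of Laplace transforms shows that $\varsigma_1$ is $(\theta/2\pi u)^{N/2}$ times Lebesgue measure. So $P_uF$ is the convolution of a function bounded by $1$ with a product Gaussian density of variance $u/\theta$, and the bound follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AH} A. Adhikari and J. Huang. Dyson Brownian motion for general $\beta$ and potential at the edge. arXiv:1810.08308.
\bibitem{AgH} A. Aggarwal and J. Huang. Edge rigidity of Dyson Brownian motion with general initial data. arXiv:2308.04236.
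\bibitem{BF} T. H. Baker and P. J. Forrester. The Calogero--Sutherland model and generalized classical polynomials. \emph{Comm. Math. Phys.} 188, 1997.
\bibitem{Bi} P. Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46, 1997.
\bibitem{Bor} F. Bornemann. Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge. arXiv:2403.07628.
\bibitem{Bou} P. Bourgade. Extreme gaps between eigenvalues of Wigner matrices. \emph{J. Eur. Math. Soc.} 24, 2022.
\bibitem{BEY} P. Bourgade, L. Erd\H{o}s and H.-T. Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332, 2014.
\bibitem{BH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390, 2022. arXiv:2103.06841.
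\bibitem{CP} M. Capitaine and S. P\'ech\'e. Fluctuations at the edges of the spectrum of the full rank deformed GUE. \emph{Probab. Theory Related Fields} 165, 2016.
\bibitem{CL} E. C\'epa and D. L\'epingle. Diffusing particles with electrostatic repulsion. \emph{Probab. Theory Related Fields} 107, 1997.
\bibitem{Du} C. F. Dunkl. Differential-difference operators associated to reflection groups. \emph{Trans. Amer. Math. Soc.} 311, 1989.
\bibitem{Dy} F. J. Dyson. A Brownian-motion model for the eigenvalues of a random matrix. \emph{J. Math. Phys.} 3, 1962.
\bibitem{Fo} P. J. Forrester. The averaged characteristic polynomial for the Gaussian and chiral Gaussian ensembles with a source. \emph{J. Phys. A} 46, 2013. arXiv:1203.5838.
\bibitem{FRS} P. J. Forrester, A. A. Rahman and B.-J. Shen. Edge density expansions for the classical Gaussian and Laguerre ensembles. arXiv:2603.22974.
\bibitem{FT} P. J. Forrester and A. K. Trinh. Optimal soft edge scaling variables for the Gaussian and Laguerre even $\beta$ ensembles. arXiv:1812.07750.
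\bibitem{GXZ} V. Gorin, J. Xu and L. Zhang. Airy$_\beta$ line ensemble and its Laplace transform. Preprint, 2024.
\bibitem{HXX} J. Huang, S. Xu and Y. Xu. Dynamical edge universality and the Airy$_\beta$ line ensemble. arXiv:2611.25364.
\bibitem{JM} I. M. Johnstone and Z. Ma. Fast approach to the Tracy--Widom law at the edge of GOE and GUE. \emph{Ann. Appl. Probab.} 22, 2012.
\bibitem{LX} B. Landon and T. Xian. Edge homogenization of Dyson Brownian motion and applications. arXiv:2509.14192.
\bibitem{LY} B. Landon and H.-T. Yau. Edge statistics of Dyson Brownian motion. arXiv:1712.03881.
\bibitem{LS} J. O. Lee and K. Schnelli. Edge universality for deformed Wigner matrices. \emph{Rev. Math. Phys.} 27, 2015.
\bibitem{NS} M. Nazarov and E. Sklyanin. Integrable hierarchy of the quantum Benjamin--Ono equation. \emph{SIGMA} 9, 2013.
\bibitem{RRV} J. A. Ram\'irez, B. Rider and B. Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24, 2011.
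\bibitem{Ro1} M. R\"osler. Generalized Hermite polynomials and the heat equation for Dunkl operators. \emph{Comm. Math. Phys.} 192, 1998.
\bibitem{Ro2} M. R\"osler. Positivity of Dunkl's intertwining operator. \emph{Duke Math. J.} 98, 1999.
\bibitem{SX} K. Schnelli and Y. Xu. Convergence rate to the Tracy--Widom laws for the largest eigenvalue of Wigner matrices. arXiv:2102.04330.
\bibitem{SV} A. N. Sergeev and A. P. Veselov. Dunkl operators at infinity and Calogero--Moser systems. arXiv:1311.0853.
\bibitem{St} E. M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.
\bibitem{TW} C. A. Tracy and H. Widom. Level-spacing distributions and the Airy kernel. \emph{Comm. Math. Phys.} 159, 1994.
\end{thebibliography}

\end{document}
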